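# Quantum spin chains with no quasi-local conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that energy and magnetization are the only conserved quantities of the spin-1 XY chain among all absolutely summable interactions. No decay rate, no bound on the number of spins in a term, and no translation invariance is assumed. We prove the same for a nearest-neighbour chain in every local dimension at least three, and a corresponding result for generic weak three-particle perturbations of the spin-½ XX chain. The method parallels Grant and Hydon's idea of classifying conservation laws by the *root* of their characteristic.

## 1. The problem and earlier results

A non-integrable spin chain is expected to have only the obvious extensive conserved quantities. For quantities of **finite range** this is known in many models. Shiraishi [2] proved it for the XYZ chain in a field. Later work covers the mixed-field Ising chain [3], symmetric nearest-neighbour spin-½ chains [4], and large families of spin-1 chains [5, 6]. Hokkyo [7] gave a general criterion. These proofs start from the longest term of the candidate quantity.

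A **quasi-local** quantity has no longest term, and such quantities cannot be ignored. In the XXZ chain they govern ballistic spin transport and are needed to describe stationary states [8]. Numerical work has suggested that non-integrable chains may have them too [9, 10].

Shiraishi and Tasaki [11] raise the problem of excluding quasi-local quantities, and give a partial result for their models in dimension at least two (their Appendix A.1). Jakšić, Pillet and Szczepanek [12] single out the classification of constants of motion as one of the two model-dependent problems in their theory of approach to equilibrium. The classification they describe is again for finite range.

To my knowledge, no finite-range translation-invariant Hamiltonian was known to have only the obvious conserved quantities even among all exponentially decaying interactions. We give such Hamiltonians, for the larger class of all summable interactions.

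**Method.** Grant and Hydon [1] attach to a conservation law of a difference equation a root, obtained by evaluating its characteristic on solutions. They show that the root vanishes only for trivial laws, that it solves a linear equation, and that not every solution of that equation is a root. Our argument has three analogous steps, and we borrow their terms. Our characteristic of $Q$ is the derivation $[Q,\cdot\,]$, and our root is its lowest-order part at the fully polarized state.

The obstacle is that a conserved quantity with zero root could count bound states. We exclude bound states of any number of particles by a positive commutator, in the spirit of Lavine [13]. We then constrain the roots by scattering, an idea due to Coleman–Mandula [14] and Zakharov–Schulman [15].

## 2. Results

Each site of $\mathbb Z$ carries $\mathbb C^{M+1}$, with occupation basis $|0\rangle,\dots,|M\rangle$. Let $b|m\rangle=|m-1\rangle$ and $b|0\rangle=0$. Let $N$ be the total occupation, and put
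$$H^{(M)}=\sum_y\,(b_y^*b_{y+1}+b_{y+1}^*b_y).$$
For $M=1$ this is the XX chain. For $M=2$ we have $S^+=\sqrt2\,b^*$, so
$$H^{(2)}=\sum_y\,(S^x_yS^x_{y+1}+S^y_yS^y_{y+1})$$
is the spin-1 XY chain, and $N$ is the magnetization up to a constant.

Consider a formal sum $Q=\sum_X\Phi(X)$ over finite sets $X\subset\mathbb Z$, where $\Phi(X)$ acts on $X$ and need not be self-adjoint. Put
$$\theta(R)=\sup_y\sum_{X\ni y,\ \operatorname{diam}X\ge R}\|\Phi(X)\|.$$
Call $Q$ **summable** if $\theta(0)<\infty$ and $\theta(R)\to0$. For translation-invariant $\Phi$ this says only that $\sum_{X\ni0}\|\Phi(X)\|<\infty$.

The **characteristic** of $Q$ is $\delta_Q(A)=\sum_X[\Phi(X),A]$, defined for local $A$. Write $Q\equiv Q'$ if $\delta_Q=\delta_{Q'}$. This ignores constants and telescoping sums. For a finite-range Hamiltonian $H$, the relation $[H,Q]=\lambda Q$ means
$$[H,\delta_Q(A)]-\delta_Q([H,A])=\lambda\,\delta_Q(A)\quad\text{for all local }A.\tag{1}$$
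We require (1) only for matrix elements between configurations with finitely many particles.

**Theorem 1.** Let $H=H^{(M)}$ with $M\ge2$, and let $h,\lambda\in\mathbb R$. Suppose $Q$ is summable and $[H+hN,Q]=\lambda Q$. If $\lambda=0$, then $Q\equiv c_1H+c_2N$ for some constants $c_1,c_2$. If $\lambda\neq0$, then $Q\equiv0$.

For the second result take $M=1$. Let $u$ be a self-adjoint operator on sites $1,\dots,\ell$ that conserves $N$ and annihilates all states with at most two particles. Index its three-particle matrix by increasing triples $a,a'$ of sites. For $k\in\mathbb T^3$ put
$$e_a(k)=6^{-1/2}\det(e^{-ik_pa_q})_{p,q},\qquad \Gamma(k)=\sum_{a,a'}e_a(k)\,u_{aa'}\,\overline{e_{a'}(k)}.$$
Let $U$ be the sum of all translates of $u$.

**Theorem 2.** Suppose $\Gamma\not\equiv0$. There is $\varepsilon_0>0$ such that, for $0<|\varepsilon|<\varepsilon_0$, the conclusion of Theorem 1 holds for $H=H^{(1)}+\varepsilon U$ and every summable $Q$ that is translation invariant or commutes with $N$.

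The mean of $\Gamma$ is $\sum_au_{aa}$, so the hypothesis fails only on a proper linear subspace. An example is $u=n_1n_2n_3$, where $n_y=b_y^*b_y$.

**Corollary 3.** Let $H$ be as in either theorem, with time evolution $\tau^t$. Let $\Phi$ be self-adjoint, translation invariant and summable. Then $Q\equiv c_1H+c_2N$ in each of the following cases.

(a) The density $E_\Phi=\sum_{X\ni0}\Phi(X)/|X|$ is a constant of motion in the sense of [12]. That is, $\nu(\tau^tE_\Phi)=\nu(E_\Phi)$ for all $t$ and all translation-invariant states $\nu$.

(b) The derivation $i\delta_Q$ extends to the generator of a strongly continuous automorphism group, and some KMS state of that group at inverse temperature 1 is $\tau$-invariant.

By (b), every stationary generalized Gibbs state in this class is an ordinary grand-canonical state.

**Scope.** The theorems fail for $M=1$ and for $\varepsilon=0$, where the chain is free. They concern operator-norm summability, and so do not cover all pseudolocal charges defined by the Hilbert–Schmidt norm. They do not prove thermalization.

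## 3. The root determines the conserved quantity

This section applies to both families of Hamiltonians.

### Matrices

Let $\alpha,\beta$ denote configurations with finitely many particles, and $\emptyset$ the empty one. Subtract a constant from each $\Phi(X)$ so that $\langle\emptyset|\Phi(X)|\emptyset\rangle=0$. Then
$$Q(\alpha,\beta)=\sum_X\langle\alpha|\Phi(X)|\beta\rangle$$
converges absolutely, because only sets $X$ meeting $\alpha$ or $\beta$ contribute. We have $\delta_Q(A)=QA-AQ$ entrywise. The quasi-local algebra is simple, so this matrix determines $\delta_Q$.

The matrices of $H$ and of local operators have finitely many nonzero entries in each row and column. By (1), the matrix $HQ-QH-\lambda Q$ commutes with all local matrix units, so it is scalar. Its $(\emptyset,\emptyset)$ entry is zero. Hence
$$HQ-QH=\lambda Q.\tag{2}$$

The part of $\Phi(X)$ that raises $N$ by $s$ has norm at most $\|\Phi(X)\|$, and (2) holds separately for each **charge** $s$. The field $h$ only replaces $\lambda$ by $\lambda-hs$, and taking adjoints reverses $s$. So we assume $h=0$ and that $Q$ has a definite charge $s\ge0$.

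We will also use **averaging**. For $|\zeta|=1$, the matrices $L^{-1}\sum_{j=1}^L\zeta^{-j}Q(\alpha+j,\beta+j)$, where $+j$ denotes translation, come from interactions with the same bound $\theta$. A subsequence of these interactions converges for every $X$. Since the tails are uniformly small, the matrices converge entrywise. The limit $Q'$ is summable, solves (2), and satisfies $Q'(\alpha+1,\beta+1)=\zeta Q'(\alpha,\beta)$.

Let $\Omega_n$ be the set of $n$-particle configurations, and $H_n$ the restriction of $H$ to $\ell^2(\Omega_n)$. Let $Q_{m,n}$ be the block of $Q$ from $n$ to $m$ particles.

**Definition.** The **root** of $Q$ is the matrix $q=Q_{1,1}$ if $s=0$, and the function $F=Q_{s,0}$ on $\Omega_s$ if $s\ge1$.

By (2), the root solves the linear equation $[H_1,q]=\lambda q$ or $H_sF=\lambda F$.

### Connected parts

Let $\Pi_R$ project onto configurations of diameter at most $R$. For a matrix $A$ define
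$$A^c(\alpha,\beta)=\sum_{Y\subset\{y:\ \alpha_y=\beta_y\ne0\}}(-1)^{|Y|}A(\alpha\setminus Y,\beta\setminus Y),$$
where $\alpha\setminus Y$ is $\alpha$ with the sites of $Y$ emptied.

**Lemma 4.** For $m,n\ge1$, the block $Q^c_{m,n}$ is bounded and $\|(1-\Pi_R)Q^c_{m,n}\|\to0$ as $R\to\infty$.

*Proof.* Let $V_\gamma$ add the configuration $\gamma$ to configurations with support disjoint from it, and annihilate all others. Then $A^c=\sum_\gamma(-1)^{|\operatorname{supp}\gamma|}V_\gamma AV_\gamma^*$. For $\varphi\in\ell^2(\Omega_m)$ we have $\sum_\gamma\|V_\gamma^*\varphi\|^2\le2^m\|\varphi\|^2$. Hence $\|A^c_{m,n}\|\le2^{m+n}\|A\|$.

Suppose $A$ acts on $X$. Then $A^c(\alpha,\beta)=0$ unless both configurations lie in $X$. Indeed, if they differ outside $X$, every term vanishes. If they agree at an occupied site outside $X$, the terms cancel in pairs.

Writing $\varphi_X$ for the restriction of $\varphi$ to configurations inside $X$, we get
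$$|\langle\varphi,Q^c_{m,n}\psi\rangle|\le2^{m+n}\sum_X\|\Phi(X)\|\,\|\varphi_X\|\,\|\psi_X\|\le2^{m+n}\theta(0)\|\varphi\|\|\psi\|$$
by Cauchy–Schwarz. If $\Pi_R\varphi=0$, only sets of diameter greater than $R$ contribute, and $\theta(R)$ replaces $\theta(0)$. ∎

### Bound states

Translation invariance decomposes $H_n$ into fibres $H_n(K)$ of total momentum $K\in\mathbb T$. In each fibre $\Pi_R$ has finite rank. In §4 and §7 we prove the following property.

**(NB)** For every $n\ge2$ and almost every $K$, the operator $H_n(K)$ has no eigenvalue.

**Lemma 5.** Assume (NB) and let $m\ge2$. Let $Z$ be a bounded operator into $\ell^2(\Omega_m)$ with $H_mZ=ZH'$ for some bounded self-adjoint $H'$. If $\|(1-\Pi_R)Z\|\to0$, then $Z=0$.

*Proof.* For all $t$,
$$\|Z\psi\|\le\|\Pi_Re^{-itH_m}Z\psi\|+\|(1-\Pi_R)Z\|\,\|\psi\|.$$
The RAGE theorem [16] says that the time average of $\|Ce^{-itA}\varphi\|^2$ tends to zero if $C$ is compact and $A$ has no eigenvalues. Apply it in each fibre and use dominated convergence. The first term on the right then has lower limit zero as $t\to\infty$. Now let $R\to\infty$. ∎

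**Proposition 6.** Assume (NB). If the root of $Q$ vanishes, then $Q\equiv0$.

*Proof.* Otherwise let $n$ be least with $Q_{n+s,n}\ne0$. Then $n\ge1$ and $n+s\ge2$. By minimality, $Q_{n+s,n}=Q^c_{n+s,n}$. By (2), this block intertwines $H_{n+s}$ and $H_n+\lambda$. Lemmas 4 and 5 show that it is zero. ∎

## 4. The chains $H^{(M)}$ have no bound states

Let $M\ge2$ and $n\ge2$. List the particle positions in order, so that
$$\Omega_n=\{x\in\mathbb Z^n:\ x_1\le\dots\le x_n,\ \ x_{i+M}>x_i\}.$$
All hopping amplitudes equal 1. Thus $H_n$ is the adjacency operator of $\Omega_n$ as an induced subgraph of $\mathbb Z^n$. Write $\mathbf 1=(1,\dots,1)$ and $\mathbf e=(0,\dots,0,1)$.

For a function $G$ on $\Omega_n$, put $\rho(j)^2=\sum_{x_1=j}|G(x)|^2$. Call $G$ **tight** if $\rho$ is bounded and
$$\sup_j\sum_{x_1=j,\ x_n-x_1>R}|G(x)|^2\to0\quad(R\to\infty).$$
A root $F=Q_{s,0}$ is tight, because only sets $X\ni j$ contribute to its restriction to $\{x_1=j\}$. An eigenvector of $H_n(K)$ also defines a tight function.

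**Proposition 7.** Let $F$ be tight, with $H_nF=\lambda F$ and $\lambda$ real. If $n\ge3$, then $F=0$. If $n=2$, then $F(x+\mathbf1)=-F(x)$ and $\lambda F=0$. In particular, (NB) holds.

*Proof.* **Step 1: a positive commutator.** Let $T|x\rangle=|x+\mathbf e\rangle$ move the last particle one step right. This is an isometry, and $T^*H_nT=H_n$. Therefore
$$[H_n,T]=(1-TT^*)H_nT.$$
Here $1-TT^*$ projects onto $\partial=\{x\in\Omega_n:x-\mathbf e\notin\Omega_n\}$. Let $m(x)$ and $m'(x)$ be the occupations of the sites $x_n$ and $x_n-1$. Then
$$\partial=\{m\ge2\}\cup\{m=1,\ m'=M\}.$$

The configuration $x+\mathbf e$ has $m=1$ and $m'=m(x)-1$. A single hop takes it into $\partial$ in exactly the following ways.

- The last particle hops back. This requires $x\in\partial$.
- (I) A second particle hops from $x_n$ to $x_n+1$. This requires $m(x)\ge2$. The result has $m=2$ and $m'\le M-2$.
- (II) A particle hops from $x_n-1$ to $x_n$ and fills that site. This requires $m(x)=M$ and $m'(x)\ge1$. The result has $m=1$ and $m'=M$.

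In cases I and II, draw an arrow from $x$ to the result. Both ends lie in $\partial$. Each vertex has at most one incoming and one outgoing arrow of each type.

Every vertex of this graph has degree at most 2. A vertex with $m=1$ can only have an incoming arrow II. A vertex with $m\ge2$ has an outgoing arrow I. It cannot also have both an incoming I and an outgoing II, since that would force $M=2$ and $1\le m'\le0$.

Consequently, for $\psi\in\ell^2(\Omega_n)$,
$$2\operatorname{Re}\langle\psi,[H_n,T]\psi\rangle=\mathcal E(\psi):=\sum_{x\to z}|\psi(x)+\psi(z)|^2+\sum_{x\in\partial}(2-\deg x)|\psi(x)|^2,$$
and every term is nonnegative.

If $n\ge3$, every component of the graph contains a vertex of degree at most 1. To see this, follow arrows I backwards. Each step lowers $x_n$ and fixes $x_{n-2}$, so the process stops. The last vertex either has degree at most 1 or has an arrow II to a vertex of degree 1. Hence $\mathcal E(G)=0$ forces $G=0$ on $\partial$.

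**Step 2: a virial bound.** Let $G$ be a tight solution, and let $\psi$ be its restriction to $a\le x_1\le b$. Then
$$\langle\psi,[H_n,T]\psi\rangle=\langle(H_n-\lambda)\psi,T\psi\rangle-\langle T^*\psi,(H_n-\lambda)\psi\rangle.$$
The operators $T$ and $T^*$ preserve $x_1$. Inside the strip, $(H_n-\lambda)\psi$ is supported on $x_1=a$ and $x_1=b$, with norms at most $\rho(a-1)$ and $\rho(b+1)$. Fatou's lemma gives
$$\mathcal E(G)\le4\sup\rho\cdot\Big(\liminf_{a\to-\infty}\rho(a)+\liminf_{b\to+\infty}\rho(b)\Big)<\infty.\tag{3}$$

**Step 3: unique continuation.** For $n\ge3$, let $\mathcal S$ be the set of all tight solutions. For $n=2$, let $\mathcal S$ be the set of tight solutions of the form $G(x)=P(x)+P(x+\mathbf1)$ with $P$ bounded. This set has three properties.

1. Pointwise limits of translates of an element of $\mathcal S$ lie in $\mathcal S$.
2. If $G\in\mathcal S$ and $\mathcal E(G)=0$, then $G=0$ on $\partial$. For $n\ge3$ this is Step 1. For $n=2$ we have $\partial=\{(j,j)\}$, and $\mathcal E(G)=0$ says that $(-1)^jP(j,j)$ is affine in $j$. Being bounded, it is constant, so $G(j,j)=0$.
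3. If $G\in\mathcal S$ vanishes on $\partial$, then $T^*G\in\mathcal S$. Indeed $G=TT^*G$, so $H_nT^*G=T^*H_nG=\lambda T^*G$.

The sets $\partial_k=\bigcup_{0\le l<k}(\partial+l\mathbf e)$ exhaust $\Omega_n$. Fix $G\in\mathcal S$. Let $\mathcal X$ be the set of pointwise limit points of $G(\cdot+j\mathbf1)$ as $j\to+\infty$. It is nonempty, compact and translation invariant.

Suppose $G'\in\mathcal X$ vanishes on $\partial_k$. Then $T^{*k}G'\in\mathcal S$, and it has finite $\mathcal E$ by (3). Let $G''\in\mathcal X$ be a limit point of $G'(\cdot+j\mathbf1)$ as $j\to\infty$. Each term of $\mathcal E(T^{*k}G'')$ is a limit of distinct terms of a convergent series, so it is zero. By property 2, $G''$ vanishes on $\partial_{k+1}$.

Induction and compactness give $0\in\mathcal X$. By tightness, $\liminf_{b\to+\infty}\rho(b)=0$. The same argument applies at $-\infty$, so $\mathcal E(G)=0$ by (3). Thus every element of $\mathcal S$ vanishes on $\partial$. Iterating property 3 gives $\mathcal S=\{0\}$.

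This proves the claim for $n\ge3$. For $n=2$ it gives $F(x)+F(x+\mathbf1)=0$. The terms of $H_2F$ then cancel in pairs, so $\lambda F=0$. ∎

## 5. Roots of charge zero

Lemmas 8–10 apply to both families. Let $s=0$ and write $Q_n=Q_{n,n}$. Each $\Phi(X)$ and its adjoint annihilate configurations with no particle in $X$. By Cauchy–Schwarz, $\|Q_n\|\le n\theta(0)$, and $Q_n$ is the norm limit of its finite-range truncations.

**Lemma 8.** The root $q$ is a Fourier multiplier $f(k)$ with $f$ continuous, and $\lambda q=0$.

*Proof.* We have $H_1=2\cos k$. Let $\hat x$ be the position operator and $V=i[H_1,\hat x]$, which is $2\sin k$ up to sign. As $t\to\infty$,
$$e^{itH_1}e^{ia\hat x/t}e^{-itH_1}=e^{ia(V+\hat x/t)}\to e^{iaV}\quad\text{strongly}.$$
Since $q$ is a norm limit of band matrices, $\|[q,e^{ia\hat x/t}]\|\to0$. Conjugation by $e^{itH_1}$ multiplies $q$ by a phase. Hence $[q,V]=0$.

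Now $H_1^2=4-V^2$, so $qH_1^2=H_1^2q=q(H_1+\lambda)^2$. As $2H_1+\lambda$ has dense range, $\lambda q=0$. Thus $q$ commutes with $\cos k$ and $\sin k$, and is a multiplier. Averaging with $\zeta=1$ leaves $q$ unchanged, and truncation then approximates $f$ uniformly by trigonometric polynomials. ∎

To find which $f$ occur, we may therefore assume that $Q$ is translation invariant and $\lambda=0$.

Let $W_n=\{x\in\mathbb Z^n:x_1\le\dots\le x_n\}$, with adjacency operator $H^0_n$. The standard free-fermion substitution $x_i\mapsto x_i+i$ identifies $\ell^2(W_n)$ with the antisymmetric functions on $\mathbb Z^n$. After Fourier transformation, $H_n^0$ is multiplication by $\sum_i2\cos k_i$. Let $f_n$ be multiplication by $\sum_if(k_i)$.

In Theorem 1 put $n_0=M+1$. In Theorem 2 put $n_0=3$, and identify $\Omega_n$ with $W_n$ by subtracting $i$ from the position of the $i$-th particle. In both cases, $\Omega_n=W_n$ and $H_n=H_n^0$ for $n<n_0$. Extend $Q_{n_0}$ by zero to $\ell^2(W_{n_0})$.

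**Lemma 9.** Assume (NB). Then $Q_{n_0}-f_{n_0}$ is compact in almost every fibre.

*Proof.* Let $2\le n\le n_0$, and suppose that $Q_j=f_j$ for all $j<n$. Let $\chi_{j,L}$ project onto $\{x_{j+1}-x_j>L\}$. If $\Phi$ has finite range and $L$ is large, then
$$Q_n\chi_{j,L}=(Q_j\otimes1+1\otimes Q_{n-j})\chi_{j,L}.$$
The same identity holds for $f_n$ if $f$ is a trigonometric polynomial. By norm approximation, both identities hold in general up to errors that vanish as $L\to\infty$. Thus $\|(Q_n-f_n)\chi_{j,L}\|\to0$ for each $j$.

A configuration of large diameter has a large gap, so $\|(Q_n-f_n)(1-\Pi_R)\|\to0$. If $n<n_0$, the difference commutes with $H_n$, and Lemma 5 applied to its adjoint shows that it is zero. This continues the induction. For $n=n_0$ we obtain compactness. ∎

On $\mathbb T^n$, $n\ge3$, consider the vector field
$$\mathcal Y=(\sin k_2-\sin k_3)\partial_1+(\sin k_3-\sin k_1)\partial_2+(\sin k_1-\sin k_2)\partial_3.$$
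Its flow preserves volume, $\sum_ik_i$ and $\sum_i\cos k_i$.

**Lemma 10.** Suppose $f_n$ is constant along $\mathcal Y$ on an open set whose projection to the first coordinate is all of $\mathbb T$. Then $f\in\operatorname{span}\{1,\cos k\}$.

*Proof.* On a box $I_1\times\dots\times I_n$ in that set, as distributions,
$$\sum_{\rm cyclic}(\sin k_2-\sin k_3)f'(k_1)=0.$$
Test in $k_2$ and $k_3$ against functions $\varphi_2,\varphi_3$ of integral one with $\int\varphi_2\sin\ne\int\varphi_3\sin$. This gives $f'=c+c'\sin k$ on $I_1$. The intervals $I_1$ cover the circle, and the constants agree on overlaps. Periodicity forces $c=0$. ∎

**Proposition 11.** For $H^{(M)}$ with $M\ge2$, we have $f\in\operatorname{span}\{1,\cos k\}$.

*Proof.* Let $n=M+1$. Then $W_n\setminus\Omega_n=\mathbb Z\mathbf1$. Work in a fibre where Lemma 9 and (2) hold, and write $Q,H,H^0$ for the fibre operators.

The fibre consists of the antisymmetric $L^2$ functions on the torus $\{\sum k_i=K\}$. The excluded configuration gives a unit vector $e$. This vector is a Vandermonde determinant, so $e(k)\ne0$ almost everywhere. With $P=1-|e\rangle\langle e|$, we have $H=PH^0P$ and $Q=PQP$. The operator $H^0$ is multiplication by a nonconstant analytic function, so its spectrum is absolutely continuous.

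Let $P_\perp$ project onto the orthogonal complement of the $H^0$-cyclic subspace of $e$. It commutes with $H^0$ and annihilates $e$. The operator $Z=P_\perp(Q-f_n)$ is compact. Since $P_\perp H^0Q=P_\perp HQ=P_\perp QH^0P$, we have
$$[H^0,Z]=|g\rangle\langle e|,\qquad g=-P_\perp QH^0e.$$

Let $\sigma_g$ and $\sigma_e$ be the spectral densities of $g$ and $e$. Let $I$ be a set on which both are bounded. Put $g_t=e^{-itH^0}1_I(H^0)g$, and define $e_t$ likewise. Then
$$\frac d{dt}\langle g_t,Ze_t\rangle=i\langle g_t,g\rangle\langle e,e_t\rangle.$$
By compactness, $Ze_t\to0$ as $t\to\pm\infty$. Integrating over $t$ and using Plancherel's theorem gives $\int_I\sigma_g\sigma_e=0$. So $\sigma_g\sigma_e=0$ almost everywhere.

The spectral projection of $\{\sigma_e=0\}$ is a multiplication operator that annihilates $e$, so it is zero. Hence $g=0$. The compact operator $Z$ therefore commutes with $H^0$, which has no eigenvalues, and so $Z=0$.

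Applying $Z$ to $e$ gives $P_\perp f_ne=0$, that is, $f_ne=\phi_K(H^0)e$ for a Borel function $\phi_K$. Thus
$$\sum_if(k_i)=\phi_K\Big(\sum_i2\cos k_i\Big)$$
almost everywhere on almost every fibre. It follows that $f_n$ is invariant under the flow of $\mathcal Y$ almost everywhere, and by continuity everywhere. Apply Lemma 10. ∎

## 6. Roots of nonzero charge, and the proof of Theorem 1

Proposition 7 leaves plane waves ($s=1$) and staggered pairs ($s=2$) as possible roots. For $M=2$ the latter include the root of $\sum_y(-1)^y(S_y^+)^2$, the operator that generates the scar states of [17]. These functions solve the linear equation, but we now show that no solution of (2) has them as its root.

**Proposition 12.** For $H^{(M)}$ with $M\ge2$ and $s\ge1$, the root $F$ is zero.

*Proof.* For $s\ge3$ this is Proposition 7. Suppose $F\ne0$ and $s\le2$.

If $s=1$, then $F$ is a combination of $\zeta^{\pm x}$ with $|\zeta|=1$. After averaging and rescaling we may assume $F(x)=\zeta^x$. If $s=2$, then $\lambda=0$ and $F(x_1,x_2)=(-1)^{x_1}\varphi(x_2-x_1)$ with $\varphi\in\ell^2$, and we average with $\zeta=-1$. In both cases, $Q(\alpha+1,\beta+1)=\zeta Q(\alpha,\beta)$.

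For $\alpha\in\Omega_{s+1}$ and $y\in\mathbb Z$,
$$Q(\alpha,y)=1_{\{\alpha_y=1\}}F(\alpha\setminus\{y\})+Q^c(\alpha,y).$$
Put $\Psi(\alpha)=\sum_yQ(\alpha,y)z^y$ for $|z|=1$. By Lemma 4, $Q^c(\cdot,0)\in\ell^2$, so the series converges in $L^2(dz)$. By Parseval's identity, for almost every $z$ the contribution of $Q^c$ is square summable over configurations modulo translation. In particular, it tends to zero as $\operatorname{diam}\alpha\to\infty$. For almost every $z$ we also have
$$\Psi(\alpha+1)=\zeta z\,\Psi(\alpha),\qquad H_{s+1}\Psi=(\lambda+z+z^{-1})\Psi.$$
Fix such a $z$ outside $\{\pm\zeta,-\zeta^{-1},\pm i\}$. Extend $\Psi$ by zero to $\mathbb Z^{s+1}$.

**Case $s=1$.** Define $c(r)$ for $r\ge-1$ by
$$\Psi(x_1,x_2)=\zeta^{x_1}z^{x_2}+z^{x_1}\zeta^{x_2}+(\zeta z)^{x_1}c(x_2-x_1).$$
Then $c(r)\to0$, and for $r\ge0$,
$$(1+(\zeta z)^{-1})\,c(r+1)+(1+\zeta z)\,c(r-1)=(\zeta+\zeta^{-1}+z+z^{-1})\,c(r).$$
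The solutions are combinations of $z^r$ and $\zeta^r$, so $c=0$. But $\Psi(0,-1)=0$ gives $c(-1)=-z^{-1}-\zeta^{-1}\ne0$, a contradiction.

**Case $s=2$.** Extend $\varphi$ by zero to negative arguments. For $a,b\ge-1$ define $c$ by
$$\Psi(-a,0,b)=(-1)^a\varphi(a)z^b+\varphi(b)z^{-a}+c(a,b).$$
Then $c(a,b)\to0$ as $a+b\to\infty$, and
$$c(-1,r)=-z\varphi(r),\qquad c(r,-1)=-(-1)^rz^{-1}\varphi(r).\tag{4}$$

Let $A$ and $B$ be the forward shifts in $a$ and $b$. At each allowed configuration, the eigenvalue equation is given by the operator
$$A+A^{-1}+B+B^{-1}-zAB^{-1}-z^{-1}A^{-1}B-z-z^{-1}.$$
This operator factors as
$$(1-zB^{-1})(1-z^{-1}A^{-1})(A+B).$$
It annihilates the two explicit terms above identically. Therefore $w=z^{a-b}(A+B)c$ satisfies
$$w(a,b)-w(a-1,b)-w(a,b-1)+w(a-1,b-1)=0$$
for all $a,b\ge0$, except possibly at $(0,0)$ when $M=2$.

Sum this identity over large rectangles and use the decay of $w$. We get $w(a,b)=0$ for all $a,b\ge-1$, except possibly at $(-1,-1)$ when $M=2$. So $c$ alternates in sign along antidiagonals:
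$$c(r,-1)=(-1)^{r+1}c(-1,r)$$
for $r\ge1$, and also for $r=0$ if $M\ge3$. By (4), $(z+z^{-1})\varphi(r)=0$ for these $r$.

It remains to treat $r=0$ when $M=2$. There $c(0,0)=-c(-1,1)=z\varphi(1)=0$. Triple occupation is forbidden, so $0=\Psi(0,0,0)=2\varphi(0)$. Thus $\varphi=0$, a contradiction. ∎

**Proof of Theorem 1.** Property (NB) holds by Proposition 7. The components of nonzero charge vanish by Propositions 12 and 6. Consider the component of charge zero. If $\lambda\ne0$, its root is zero by Lemma 8. If $\lambda=0$, Proposition 11 shows that its root is that of some $c_1H+c_2N$, which we subtract. Proposition 6 finishes the proof. ∎

## 7. Proof of Theorem 2

### No bound states at weak coupling

**Proposition 13.** For $|\varepsilon|$ small, independently of $n$ and $K$, the operator $H_n(K)$ has no eigenvalue when $n\ge3$. The operator $H_2(K)$ has none when $K\ne\pi$.

*Proof.* The operator $H_2(K)$ is a free Jacobi matrix on a half-line, with hopping $|1+e^{iK}|$. This proves the second claim. Let $n\ge3$. Below, $C$ denotes constants depending only on $u$.

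**Gap variables.** In $W_n$ use the gaps $g_i=x_{i+1}-x_i\ge0$, for $1\le i\le n-1$. Let $S_i$ be the isometry raising $g_i$, and $p_i=1-S_iS_i^*$ the projection onto $g_i=0$. Let $S_0$ be the phase by which translation acts in the fibre, and let $S_n=1$. Then
$$H^0=\sum_{i=1}^n(T_i+T_i^*),\qquad T_i=S_{i-1}S_i^*.$$
Put $D_i=S_{i-1}+S_{i+1}$. The terms of $H^0$ involving gap $i$ are $S_i^*D_i+S_iD_i^*$. Hence $[H^0,S_i]=p_iD_i$, where we set $p_iD_i=0$ for $i=0,n$.

If $j=i\pm1$ is a gap index, then for every vector $\xi$,
$$\|D_i^*\xi\|\le\|D_i\xi\|,\qquad\|1_{\{g_j=r\}}\xi\|^2\le(r+1)\|D_i\xi\|^2.\tag{5}$$
The first bound holds because $D_i^*D_i-D_iD_i^*$ is a sum of projections. For the second, let $\xi_r$ be the component with $g_j=r$. The other summand of $D_i$ is an isometry, so $\|\xi_r\|\le\|\xi_{r-1}\|+\|(D_i\xi)_r\|$. Sum this and use Cauchy–Schwarz.

Let $\psi$ be an eigenvector of $H_n(K)$, and put $E_i=\|p_iD_i\psi\|^2$. In particular $E_0=E_n=0$.

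**First commutator.** We have $[H^0,T_i]=p_{i-1}D_{i-1}S_i^*-S_{i-1}p_iD_i^*$. Adding the adjoint gives $p_{i-1}D_{i-1}^*D_{i-1}-p_iD_i^*D_i$. Thus
$$2\operatorname{Re}\langle\psi,[H^0,T_i]\psi\rangle=E_{i-1}-E_i.\tag{6}$$

**Second commutator.** Fix a gap $i$. Let $\psi_r$ be the component of $\psi$ with $g_i=r$, regarded as a function of the other gaps. Define
$$v_r=2^{-r}\|D_i\psi_r\|,\qquad\Lambda_i=v_0^2+v_1^2+\sum_{r\ge1}(v_{r+1}-v_{r-1})^2.$$
Then $v_0^2=E_i$, and telescoping gives $v_r^2\le(r+1)\Lambda_i$.

Let $J_i=\sum_{r\ge0}4^{-r}|r+1\rangle\langle r|$ act on gap $i$. Then
$$[S_i^*,J_i]=|0\rangle\langle0|-3\sum_{r\ge1}4^{-r}|r\rangle\langle r|,\qquad[S_i,J_i]=3\sum_{r\ge1}4^{-r}|r+1\rangle\langle r-1|,$$
and
$$[H^0,D_i^*J_i]=D_i^*[S_i^*,J_i]D_i+D_i^*[S_i,J_i]D_i^*-\sum_{j=i\pm1}(p_jD_j)^*J_i.$$
By the first bound in (5), the real part of the expectation of the first two terms is at most
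$$v_0^2-3\sum_{r\ge1}(v_r^2-v_{r+1}v_{r-1})=4E_i-\tfrac32\Lambda_i.$$
By the second bound, $\|p_jJ_i\psi\|^2\le\sum_r4^{-r}v_r^2\le\frac{16}9\Lambda_i$. So each remaining term contributes at most $\frac43(\Lambda_iE_j)^{1/2}\le\frac14\Lambda_i+4E_j$. Altogether,
$$\operatorname{Re}\langle\psi,[H^0,D_i^*J_i]\psi\rangle\le-\Lambda_i+4(E_{i-1}+E_i+E_{i+1}).\tag{7}$$

**The perturbation.** For $1\le j\le n-2$, put $\mu_j=\|1_{\{g_j+g_{j+1}\le\ell\}}\psi\|^2$. By (5) and the bound on $v_r$,
$$\mu_j\le C\Lambda_j.\tag{8}$$

Write $U=\sum_jU_j$, where $U_j$ collects the terms in which particle $j$ is the first particle in the interaction window. Then $\|U_j\|\le\ell\|u\|$, and $U_j$ acts only on gaps $j-1,\dots,j+\ell-1$. Because $u$ needs at least three particles, $U_j$ is supported on both sides in $\{g_j+g_{j+1}\le\ell-3\}$.

Let $A_i$ be $T_i$ or $D_i^*J_i$. It has norm at most 2, and it changes each sum $g_j+g_{j+1}$ by at most 1. It commutes with $U_j$ when $|i-j|>\ell$. Since $\langle\psi,[H^0+\varepsilon U,A_i]\psi\rangle=0$, it follows that
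$$|\langle\psi,[H^0,A_i]\psi\rangle|\le C|\varepsilon|\sum_{|j-i|\le\ell}\mu_j.\tag{9}$$

**Summation.** For a nonnegative sequence write $\bar a=\sum_i2^{-i}a_i$. From (6), (9) and $E_0=0$ we get $\bar E\le\frac12\bar E+C|\varepsilon|\bar\mu$. Then (7), (8) and (9) give
$$\bar\Lambda\le C\bar E+C|\varepsilon|\bar\mu\le C|\varepsilon|\bar\Lambda.$$
For small $\varepsilon$ this forces $\Lambda_1=0$, so $D_1\psi=0$. By (5) with $j=2$, we conclude that $\psi=0$. ∎

### The roots

Property (NB) now holds, so §3 and Lemmas 8–10 apply.

Suppose $Q$ is translation invariant and $s\ge1$. For $s\ge2$, a nonzero root would be an eigenvector of $H_s(0)$, which is impossible. For $s=1$ the root is constant, and we repeat the first case of Proposition 12 with $\zeta=1$, in the original particle positions. The recurrence now holds for $r\ge1$ and forces $c=0$. The hard-core condition gives $c(0)=-2$, a contradiction. So only charge zero remains.

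Work in a three-particle fibre. There $H-H^0=\varepsilon\sum u_{aa'}|e_a\rangle\langle e_{a'}|$ has finite rank. We use the following standard facts about such perturbations [18]. The wave operators $\mathcal W_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH}e^{-itH^0}$ exist. For almost every $E$, the operator $\mathcal W_+^*\mathcal W_--1$ acts on the shell $\{\sum k_i=K,\ \sum2\cos k_i=E\}$, with its coarea measure, by the kernel $-2\pi i\,t(k,k')$. Here
$$t(k,k')=\sum_{a,a'}e_a(k)\big[\varepsilon u(1+\varepsilon\mathcal Gu)^{-1}\big]_{aa'}\overline{e_{a'}(k')},$$
$$\mathcal G_{aa'}=\langle e_a,(H^0-E-i0)^{-1}e_{a'}\rangle.$$

By Lemma 9, $Q-f_3$ is compact. Hence $Q\mathcal W_\pm=\mathcal W_\pm f_3$, and likewise for $Q^*$ and $\bar f_3$. So $f_3$ commutes with $\mathcal W_+^*\mathcal W_-$. On almost every shell this means
$$(f_3(k)-f_3(k'))\,t(k,k')=0.\tag{10}$$

Call a shell regular if $(K,E)$ is a regular value of the map $k\mapsto(\sum k_i,\sum2\cos k_i)$. The critical points of this map are the zeros of $\mathcal Y$. By Sard's theorem its critical values form a compact null set. The components of a regular shell are closed analytic orbits of $\mathcal Y$. Near a regular value the spectral densities of the $e_a$ are smooth, so $\mathcal G$ is locally bounded.

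Fix $\kappa\in\mathbb T$. With $k_1=\kappa$, the map $(k_2,k_3)\mapsto(K,E)$ is a local diffeomorphism wherever $\sin k_2\ne\sin k_3$. So some point with $k_1=\kappa$ and $\sin k_2\ne\sin k_3$ lies on a regular shell. At that point $\mathcal Y$ is transverse to $\{k_1=\kappa\}$, so all nearby orbits cross this surface.

The trigonometric polynomial $\Gamma$ is nonzero on a dense set. Choose a nearby open set whose closure lies in regular shells and avoids the zeros of $\Gamma$. The union of the orbits through it is open and contains a point with $k_1=\kappa$. By compactness of $\mathbb T$, a finite union $O$ of such sets has orbits whose first coordinates cover $\mathbb T$.

Uniformly on $O$, we have $t(k,k)=\varepsilon\Gamma(k)+O(\varepsilon^2)$. This is nonzero for small $\varepsilon\ne0$, with a threshold independent of $Q$. On an orbit meeting $O$, the analytic kernel $t$ is therefore nonzero almost everywhere. By (10), $f_3$ is constant on almost every such orbit, and by continuity on all of them.

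Lemma 10 gives $f\in\operatorname{span}\{1,\cos k\}$. Proposition 6 finishes the proof as before. ∎

## 8. Proof of Corollary 3

**(a)** Write $H=\sum_yh_y$, where the $h_y$ are self-adjoint translates of one local term and annihilate the local vacuum. Since $\|[H,\Phi(X)]\|\le C|X|\|\Phi(X)\|$, the density $E_\Phi$ lies in the domain of the generator of $\tau$. Differentiating at $t=0$ and using translation invariance gives
$$\sum_X\nu([h_0,\Phi(X)])=0$$
for every translation-invariant state $\nu$.

Let $\xi$ be a unit vector that is a finite combination of configurations. Let $\omega_L$ be the product of copies of $\xi$ spaced $L$ apart, with vacuum between them. Take $\nu$ to be the translation average of $\omega_L$. Then $\sum_y\sum_X\omega_L([h_y,\Phi(X)])=0$, where $y$ runs over one period containing the original copy.

Only the finitely many $h_y$ that overlap this copy contribute. Letting $L\to\infty$ by dominated convergence gives $\langle\xi,(HQ-QH)\xi\rangle=0$. Polarization gives (2) with $\lambda=0$, and the theorems apply.

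**(b)** Let $\sigma$ be the group and $\omega$ the state. Since $\omega$ is $\tau$-invariant, it is also a KMS state for $\tau^t\sigma\tau^{-t}$. On a simple $C^*$-algebra a KMS state determines its dynamics, by uniqueness of the modular group [19, §5.3]. So $\sigma$ and $\tau$ commute.

For local $A$, apply the closed generator of $\sigma$ to $\tau^tA-A=i\int_0^t\tau^r([H,A])\,dr$. This gives
$$\tau^t\delta_Q(A)-\delta_Q(A)=i\int_0^t\tau^r\delta_Q([H,A])\,dr.$$
Take matrix elements between configurations and differentiate at $t=0$. The result is (1) with $\lambda=0$, and the theorems apply. ∎
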